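# On Bogomolov's freeness conjecture for surfaces in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\ell\neq p$ be primes and let $\Phi$ be a field of transcendence degree at most 2 over $\mathbb F_p$ whose field of constants is infinite. We show that adjoining all $\ell$-power roots of all elements of $\Phi$ yields a field of cohomological $\ell$-dimension at most 1. This proves Bogomolov's freeness conjecture for the function fields of all surfaces over $\overline{\mathbb F}_p$. In particular, the maximal abelian extension of such a field has a projective absolute Galois group.

## 1 Introduction

We fix two distinct primes $p$ and $\ell$ and put $k=\overline{\mathbb F}_p$. For a field $\Phi$, we denote by $G_\Phi$ its absolute Galois group and by $\Phi^{\mathrm{ab}}$ its maximal abelian extension. The field $\Phi^{\mathrm{rad}}$ arises from $\Phi$ by adjoining all $\ell$-power roots of all its elements, the $\ell$-power roots of unity included. In characteristic $p$, the constants of $\Phi$ are its elements algebraic over $\mathbb F_p$.

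Bogomolov [Bo] conjectured that the commutator subgroup of an $\ell$-Sylow subgroup of $G_\Phi$ is a free pro-$\ell$ group whenever $\Phi$ contains an algebraically closed field. The conjecture belongs to his programme in birational anabelian geometry, in which function fields over $k$ are the central examples (see [BT]). In the more general form due to Positselski [Po], it says
$$\operatorname{cd}_\ell(\Phi^{\mathrm{rad}})\le 1 .$$

For function fields of curves over $k$, this follows from Tsen's theorem. In dimension 2, the local case was treated by Colliot-Thélène, Ojanguren and Parimala [COP] and, for Laurent series in two variables, by Harbater [Ha]. Quadrelli and Weigel [QW] proved the group-theoretic version for pro-$\ell$ groups of elementary type. To our knowledge, the conjecture was open for the function field of every surface over $k$, even for $k(x,y)$. The theorem of Merkurjev and Suslin shows that $\Phi^{\mathrm{rad}}$ splits the $\ell$-torsion of $\operatorname{Br}(\Phi)$. The difficulty is to split the Brauer classes of all finite extensions of $\Phi$ with radicals taken from $\Phi$ alone.

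We prove that $\operatorname{cd}_\ell(\Phi^{\mathrm{rad}})\le1$ for every field $\Phi$ of transcendence degree at most 2 over $\mathbb F_p$ with infinitely many constants (Theorem 1). The constants need not form an algebraically closed field.

In Section 2, we study two families of curves on a surface over a large finite field. Each pair of curves meeting only in rational points gives a linear equation, and we determine the solutions of the resulting system. Collecting relations from split divisors is the idea of index calculus (compare [Di]). Deducing a rational vanishing theorem from a second moment estimate goes back to Garland [Ga]. The monodromy computation is the usual uniform position argument (compare [BH]).

In Section 3, we translate this into a statement on tame symbols and deduce the theorem. As a consequence, we answer a question of Mahdavi-Hezavehi on fields with divisible multiplicative group for the fields considered here.

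## 2 Split intersections on a surface

Let $\mathbb F_{Q_0}/\mathbb F_{q_0}$ be an extension of finite fields of degree $e$. Let $S$ be a smooth projective geometrically connected surface over $\mathbb F_{Q_0}$, with a generically finite separable morphism $\pi:S\to\mathbb P^2$. Let $\mathcal L$ be the $n$-th power of a very ample line bundle, where $n\ge6$. We fix $m\ge 2e+3$ such that $\pi^*\mathcal O(m)\not\cong\mathcal L$.

The number $q$ runs through the large powers of $q_0$ with $\mathbb F_q\cap\mathbb F_{Q_0}=\mathbb F_{q_0}$. We put
$$Q=q^e,\qquad \varepsilon=q^{-1/2}.$$
All implied constants are independent of $q$. The varieties whose points we count are fibres of finitely many morphisms of finite type which do not depend on $q$. Hence the Lang–Weil estimates [LW] apply to them uniformly. Such a variety of dimension $h$ has $O(q^h)$ points over $\mathbb F_q$, and it has $q^h(1+O(\varepsilon))$ points if it is geometrically irreducible.

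The scheme $\bar S=S\otimes_{\mathbb F_{q_0}}k$ is a disjoint union of $e$ surfaces, and $\pi$ induces a morphism $\varpi:\bar S\to\mathbb P^2_k$. For a subscheme $T$ of $S_{\mathbb F_Q}$, we write $\bar T=T\otimes_{\mathbb F_q}k\subseteq\bar S$. We fix a dense open subset $O\subseteq\mathbb P^2_{\mathbb F_{q_0}}$ over which $\varpi$ is finite étale, and put $S^0=\varpi^{-1}(O)$.

A *rational point* is an element $P\in S(\mathbb F_Q)$. The set $\bar P$ then has one element on each component of $\bar S$. We call $P$ *regular* if $\bar P\subseteq S^0$ and $\varpi$ is injective on $\bar P$. Two regular points $P,R$ are *related* if $\varpi(\bar P)=\varpi(\bar R)$. Otherwise these two images are disjoint. A regular point is related to $O(1)$ others.

Our two families of curves come from the $\mathbb F_q$-vector spaces
$$W_1=H^0(\mathbb P^2_{\mathbb F_q},\mathcal O(m)),\qquad W_2=H^0(S_{\mathbb F_Q},\mathcal L).$$
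The space $W_1\otimes k$ surjects onto the sections on any subscheme of $\mathbb P^2_k$ of length at most $2e+4$. The space $W_2\otimes k=H^0(\bar S,\mathcal L)$ surjects onto the sections on any subscheme having length at most 7 on each component of $\bar S$. All dimension counts below rest on these two facts.

* $\mathcal A$ is the set of geometrically integral curves $A\subset S_{\mathbb F_Q}$ which are pullbacks of smooth plane curves of degree $m$ that are defined over $\mathbb F_q$ and meet $O$.
* For a smooth curve $B\in|\mathcal L|$ over $\mathbb F_Q$, let $B^0$ be the set of points of $\bar B\cap S^0$ which are alone in their fibre of $\varpi|_{\bar B}$. This set is open, because $\varpi$ is finite étale over $O$. We let $\mathcal B$ be the set of those $B$ for which $B^0$ is dense in $\bar B$.

A rational point $P$ of $B\in\mathcal B$ is *good on $B$* if $\bar P\subseteq B^0$. Good points on $B$ are regular and pairwise unrelated. The intersection number $d=A\cdot B$ does not depend on $A\in\mathcal A$ and $B\in\mathcal B$. We write $A\sim B$ if $A\cap B$ consists of $d$ distinct rational points, all good on $B$.

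**Lemma 1.** *Let $Y_1,\dots,Y_r$ be distinct curves, with $r$ fixed, and let $Z$ be a set of rational points. Assume that one of the following holds.*

*(a) $W=W_2$, the $Y_i$ belong to $\mathcal A\cup\mathcal B$, $|Z|\le3$, and each $Y_i$ is smooth at the points of $Z$ lying on it.*

*(b) $W=W_1$, $r=1$, $Y_1\in\mathcal B$, and $Z$ consists of at most two good points of $Y_1$.*

*Let $W_Z\subseteq W$ be the subspace of sections vanishing on $Z$; it has index $Q^{|Z|}$. Let $d_i$ be the degree of the line bundle on $Y_i$ minus $|Z\cap Y_i|$. Put $Y=\bigcup Y_i$.*

1. *The proportion of $s\in W_Z$ whose divisor meets every $Y_i$ transversally and only in rational points is $\prod_i(d_i!)^{-1}+O(\varepsilon)$.*
2. *In case (a), all but a proportion $O(q^{-1})$ of the $s\in W_Z$ define a curve $B\in\mathcal B$ with $(\bar B\cap\bar Y)\setminus\bar Z\subseteq B^0$. If the points of $Z$ are regular and pairwise unrelated, we may also require them to be good on $B$.*
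3. *In case (b), all but a proportion $O(q^{-1})$ of the $s\in W_Z$ define a curve $A\in\mathcal A$ with $\bar A\cap\bar Y_1\subseteq Y_1^0$.*

**Proof:** For (1), we first work over $k$. Let $Y^*$ be the smooth locus of $\bar Y$ in case (a), and let $Y^*=Y_1^0$ in case (b). In case (b), $\varpi$ is injective and unramified on $Y^*$, so it embeds every finite subscheme of $Y^*$ into the plane. In both cases, therefore, $\bar Z$ together with any subscheme of $Y^*$ of length at most 4 imposes independent conditions. Moreover, no point of $\bar Y\setminus\bar Z$ is a base point of $W_Z$.

Let $\Omega\subseteq W_Z\otimes k$ be the dense open set of sections with the following properties: they vanish identically on no component of $\bar Y$, their zeros at $\bar Z$ are simple on each component, and their remaining zeros on $\bar Y$ lie in $Y^*$.

Let $C$ be a component of $\bar Y_i$. The zeros on $C$ outside $\bar Z$ form a finite flat cover $T_C\to\Omega$ of degree $d_i$. The scheme $T_C$ is open in a vector bundle over $(C\cap Y^*)\setminus\bar Z$, so it is smooth and irreducible. A double zero at a given point imposes two conditions, so the cover is generically étale. The variety of ordered pairs of distinct zeros on $C$ is open in a vector bundle over an irreducible surface. Hence the monodromy of $T_C$ is 2-transitive.

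Fix $R\in (C\cap Y^*)\setminus\bar Z$ and take a general section with a double zero at $R$ along $C$. It lies in $\Omega$, and its zero at $R$ is exactly double. It has no other multiple zero, since a second one imposes two further conditions and moves in dimension 1.

Over the strict henselization of $\Omega$ at this section, the union of all the covers is a disjoint union of copies of the base and one connected piece of degree 2. That piece is normal, hence irreducible, and it is generically separable. So the joint monodromy group contains an element which is a transposition on $T_C$ and trivial on the other covers. By 2-transitivity, the conjugates of this element generate the symmetric group of $T_C$. As $C$ was arbitrary, the joint monodromy group is the product of all these symmetric groups.

Now consider the $\mathbb F_q$-variety of sections in $\Omega$ with simple zeros, together with an ordering of the zeros outside $Z$ on each $Y_i$. It is a subvariety of
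$$W_Z\times\prod_i\operatorname{Res}_{\mathbb F_Q/\mathbb F_q}\bigl(Y_i^{d_i}\bigr).$$
We have shown that it is geometrically irreducible, of dimension $\dim_{\mathbb F_q}W_Z$. Each section of $\Omega$ counted in (1) accounts for exactly $\prod d_i!$ of its $\mathbb F_q$-points. Thus (1) follows from the Lang–Weil estimate.

For (2) and (3), it suffices to check the assertions for a general element of $W_Z\otimes k$. Its divisor, on $\bar S$ in case (a) and on the plane in case (b), is smooth. Indeed, a singularity imposes three conditions at a point which is not prescribed, and two at a prescribed point.

In case (a), a general $\bar B$ avoids the finitely many points of $\bar Y\setminus (S^0\cup\bar Z)$. Consider the pairs $R\neq R'$ with $R\in\bar Y\cap S^0$ and $\varpi(R)=\varpi(R')$. They form a family of dimension at most 1. If neither point lies in $\bar Z$, passing through both imposes two conditions. There are only finitely many pairs in a fibre over $O$ with exactly one point in $\bar Z$, and each imposes one condition. No such pair has both points in $\bar Z$ if the points of $Z$ are regular and unrelated. This gives (2).

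In case (b), the plane curves through $\varpi(\bar Z)$ define a birational map of the plane onto its image. On each component of $\bar S$, the pulled-back system thus has finite base locus and two-dimensional image. By Bertini's irreducibility theorem [Jo, Théorème 6.3], its general member is irreducible. This member is a Cartier divisor which is smooth on $S^0$, so it is reduced. It also avoids the finite set $\bar Y_1\setminus Y_1^0$. $\square$

We give $\mathcal A$ and $\mathcal B$ the uniform probability measures. By the case $Z=\emptyset$ of the preceding arguments, each family makes up a proportion $1-O(q^{-1})$ of its linear system. In particular $|\mathcal A|\gg Q/\varepsilon$, since $m\ge2e+3$. Put
$$\kappa_1=\frac1{(d-1)!},\qquad\kappa_2=\frac1{(d-2)!}.$$
For $A\in\mathcal A$ and unrelated regular points $P,R$ of $A$, Lemma 1 gives
$$\Pr_B[A\sim B,\ P\in B]=\frac{\kappa_1+O(\varepsilon)}{Q},\qquad \Pr_B[A\sim B,\ P,R\in B]=\frac{\kappa_2+O(\varepsilon)}{Q^2}.\tag{1}$$
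The second probability is zero if $P\neq R$ are related. The formulas (1) also hold with the roles of $A$ and $B$ exchanged, for $B\in\mathcal B$ and distinct good points $P,R$ of $B$.

A *flag* is a pair $(A,P)$ with $P$ a regular point of $A\in\mathcal A$, or a pair $(B,P)$ with $P$ a good point of $B\in\mathcal B$.

**Proposition 1.** *Let $q$ be sufficiently large, and let $c$ be a $\mathbb Q$-valued function on the flags such that*
$$\sum_{P\in A\cap B}c(A,P)=\sum_{P\in A\cap B}c(B,P)\qquad\text{whenever }A\sim B.\tag{2}$$
*Then the value of $c$ on a flag depends only on its point.*

**Proof:** For a regular point $P$, let $\mathcal B_P$ be the set of $B\in\mathcal B$ on which $P$ is good. By Lemma 1, it has probability $(1+O(\varepsilon))/Q$. Subtracting a function of $P$ from $c$ preserves (2). We may therefore assume
$$\sum_{B\in\mathcal B_P}c(B,P)=0\quad\text{for all regular }P,\tag{3}$$
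and we have to show that $c=0$.

Denote the two sides of (2) by $X_1(A,B)$ and $X_2(A,B)$, and set both equal to zero if $A\not\sim B$. Put
$$N_1=\frac1Q\,\mathbb E_A\sum_Pc(A,P)^2,\qquad N_2=\frac1Q\,\mathbb E_B\sum_Pc(B,P)^2.$$
By (2), we have
$$T:=\mathbb E\,X_1^2=\mathbb E\,X_2^2=\mathbb E\,X_1X_2 .$$

We first bound $T$ from below. For fixed $A$, the formulas (1) yield
$$\mathbb E_BX_1^2=\frac{\kappa_1}{Q}\sum_Pc(A,P)^2+\frac{\kappa_2}{Q^2}\Bigl(\sum_Pc(A,P)\Bigr)^2+O\Bigl(\frac\varepsilon Q\sum_Pc(A,P)^2\Bigr).$$
Here we have used Cauchy–Schwarz, the bound $|A(\mathbb F_Q)|=O(Q)$, and the fact that each point is related to $O(1)$ others. The same computation applies to $X_2$. For large $q$, we get
$$T\ge\tfrac12\kappa_1\max(N_1,N_2).\tag{4}$$

For the upper bound, define a function on $\mathcal B_P$ by
$$G_P(B)=\mathbb E_A\bigl[1_{P\in A}\,X_1(A,B)\bigr].$$
Then
$$T=\sum_P\mathbb E_B\bigl[1_{B\in\mathcal B_P}\,c(B,P)\,G_P(B)\bigr].$$
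By (3), we may subtract from $G_P$ its mean on $\mathcal B_P$. Cauchy–Schwarz now gives
$$T\ll N_2^{1/2}\Bigl(\sum_P\operatorname{Var}G_P\Bigr)^{1/2},\tag{5}$$
where the variances are taken on $\mathcal B_P$.

Fix $P$. For $A\ni P$ and a regular point $R$ of $A$, let $I_{A,R}$ be the indicator function on $\mathcal B_P$ of the event that $A\sim B$ and $R\in B$. Then $G_P=G_P'+G_P''$ with
$$G_P'=\mathbb E_A\bigl[1_{P\in A}\,c(A,P)I_{A,P}\bigr],\qquad G_P''=\mathbb E_A\Bigl[1_{P\in A}\sum_Rc(A,R)I_{A,R}\Bigr].$$
Here and below, $R$ and $R'$ denote regular points unrelated to $P$.

For $A\neq A'$, we apply Lemma 1(a) to the curves $A,A'$ and to $Z=\{P\}$. This gives $\operatorname{Cov}(I_{A,P},I_{A',P})=O(\varepsilon)$. Since $\Pr_A[P\in A]\ll Q^{-1}$ and $|\mathcal A|^{-1}\ll\varepsilon/Q$, we obtain
$$\operatorname{Var}G_P'\ll\frac\varepsilon Q\,\mathbb E_A\bigl[1_{P\in A}\,c(A,P)^2\bigr].\tag{6}$$

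Next, fix $(A,R)$. We claim that
$$\mathbb E_{A'}\Bigl[1_{P\in A'}\sum_{R'\in A'}\bigl|\operatorname{Cov}(I_{A,R},I_{A',R'})\bigr|\Bigr]\ll\frac{\varepsilon}{Q^2}.\tag{7}$$
Suppose first that $R\notin A'$ and $R'\notin A$. Then $A\ne A'$, and $R,R'$ are unrelated, because related points lie on the same members of $\mathcal A$. Lemma 1(a) with $Z=\{P,R,R'\}$ shows that the covariance is $O(\varepsilon Q^{-2})$. These terms contribute $O(\varepsilon Q^{-2})$ to (7).

In all other cases, the covariance is $O(Q^{-2})$ if $R'\ne R$, and $O(Q^{-1})$ if $R'=R$. The event $P,R\in A'$ has probability $O(Q^{-2})$, so the terms with $R\in A'$ contribute $O(Q^{-3})$. If $R\notin A'$ and $R'\in A$, there are only $O(1)$ choices of $R'\in A\cap A'$, and the contribution is again $O(Q^{-3})$. This proves (7).

From (7) and the inequality $2|uv|\le u^2+v^2$, we deduce
$$\operatorname{Var}G_P''\ll\frac{\varepsilon}{Q^2}\,\mathbb E_A\Bigl[1_{P\in A}\sum_Rc(A,R)^2\Bigr].\tag{8}$$
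Summing (6) and (8) over $P$ gives $\sum_P\operatorname{Var}G_P\ll\varepsilon N_1$. Hence (4) and (5) imply
$$T\ll(\varepsilon N_1N_2)^{1/2}\ll\varepsilon^{1/2}\,T.$$
For large $q$ this forces $T=0$, and (4) shows that $c=0$. $\square$

## 3 Tame symbols and cohomological dimension

From now on, $k_0$ is an infinite subfield of $k$, and $F=k_0(x,y)$.

### 3.1 Moving a cycle

Let $E$ be a finite separable extension of $k(x,y)$. Let $S$ be a smooth projective model of $E$ over $k$ on which $(x,y)$ defines a morphism $\pi:S\to\mathbb P^2$, and let $L$ be a very ample line bundle on $S$. We use the Gersten complex
$$K_2(E)\xrightarrow{\ \partial\ }\bigoplus_Ck(C)^\times\longrightarrow\bigoplus_P\mathbb Z ,$$
where $C$ runs through the irreducible curves and $P$ through the closed points of $S$. The component of $\partial\{f,g\}$ at $C$ is the residue class of
$$(-1)^{v_C(f)v_C(g)}\,g^{v_C(f)}f^{-v_C(g)}.$$
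We write the middle group additively, and call an element of the kernel of the second map a *cycle*.

Let $\tilde C$ be the normalization of $C$. Since $k^\times$ is torsion, the map
$$\operatorname{div}:\bigoplus_Ck(C)^\times\to\mathcal D:=\bigoplus_C\operatorname{Div}(\tilde C)\otimes\mathbb Q$$
has torsion kernel. For distinct curves $C$ and $C'$, put
$$\langle C,C'\rangle=C'|_{\tilde C}-C|_{\tilde C'}\in\mathcal D,$$
and extend this bilinearly. If the divisors $(f)$ and $(g)$ have no common component, then
$$\operatorname{div}\partial\{f,g\}=\langle(f),(g)\rangle.\tag{9}$$

**Lemma 2.** *Let $C\subset S$ be a smooth irreducible curve and $g\in k(C)^\times$. There is a function $f\in E^\times$, whose divisor has support $Y$, with the following property. For all large $n$, there are sections $t,t'\in H^0(Y,L^n)$ which have finitely many zeros and extend to $S$. For general extensions $s,s'$, their divisors $B,B'$ are smooth irreducible curves, and*
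$$\partial\{f,s/s'\}=(C,g)-(B,f|_B)+(B',f|_{B'}).$$

**Proof:** Choose $h$ large, and choose general smooth curves $C'\in|hL-C|$ and $C''\in|hL|$. Then $Y=C\cup C'\cup C''$ is a nodal curve, and its nodes avoid the zeros and poles of $g$. Let $f$ have divisor $C+C'-C''$.

On the normalization $\tilde Y$, consider the function $\tilde g=(g,1,1)$. Let $\Sigma$ be the reduced preimage of the nodes. For large $n$, there is a section $t'$ of $L^n$ on $\tilde Y$ whose divisor is the sum of $\Sigma$, the polar divisor of $\tilde g$, and an effective divisor disjoint from $\Sigma$. Put $t=\tilde gt'$. Both sections have simple zeros along $\Sigma$, so they descend to $Y$. For large $n$ they extend to $S$, and $L^n(-Y)$ is very ample.

The extensions of $t$ have the form $s_0+\eta u$, where $\eta$ is an equation of $Y$ and $u\in H^0(S,L^n(-Y))$. Off $Y$, a singularity at a given point imposes three conditions on $u$, so the general divisor is smooth there. At a node of $Y$, the divisor is smooth because $t$ has a simple zero on each branch. At the finitely many other zeros of $t$, the differential $ds_0+u\,d\eta$ is nonzero for general $u$. Thus $B$ is smooth, and it is irreducible because it is ample. The same holds for $B'$.

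The formula follows because $s/s'$ restricts to $g$ on $C$ and to $1$ on $C'$ and $C''$. $\square$

Let $\{F^\times,E^\times\}$ denote the subgroup of $K_2(E)$ generated by the symbols $\{f,g\}$ with $f\in F^\times$ and $g\in E^\times$.

**Proposition 2.** *Let $z$ be a cycle supported on smooth curves. Then there are $\gamma\in K_2(E)$, $\beta\in\{F^\times,E^\times\}$ and an integer $N\ge1$ such that*
$$N(z-\partial\gamma)=\partial\beta .$$

**Proof:** We apply Lemma 2 to each component of $z$, with a common large $n\ge6$, and put $\mathcal L=L^n$. Choose a finite field $\mathbb F_{Q_0}$ over which $S$, $\pi$, $L$, $z$, all the data $f,Y,t,t'$ and all zeros of the sections $t,t'$ are defined. Put $\mathbb F_{q_0}=k_0\cap\mathbb F_{Q_0}$.

Since $k_0$ is infinite, it contains arbitrarily large finite fields $\mathbb F_q\supseteq\mathbb F_{q_0}$. Each satisfies $\mathbb F_q\cap\mathbb F_{Q_0}=\mathbb F_{q_0}$. We are thus in the situation of Section 2, and we take $q$ large.

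First, we move $z$ onto curves of $\mathcal B$. The extensions of a section $t$ over $\mathbb F_Q$ are the $\mathbb F_q$-points of a fixed affine space over $\mathbb F_{q_0}$. The $k$-points of this space are the extensions on $\bar S$.

The pairs of distinct points of $S^0\setminus\bar Y$ lying in one fibre of $\varpi$ form a family of dimension at most 2. Passing through such a pair imposes two conditions on the extension. So the divisor of a general extension contains only finitely many such pairs. It meets $\bar Y$ and $\bar S\setminus S^0$ in finite sets. Hence all but finitely many of its points lie in $S^0$ and are alone in their fibre.

For large $q$, we can therefore choose all the extensions over $\mathbb F_Q$ with divisors in $\mathcal B$. Modulo $\partial K_2(E)$, this replaces $z$ by a cycle $z_1$ supported on distinct curves $B_1,\dots,B_r\in\mathcal B$, with
$$\operatorname{div}z_1=\sum_{j,P}m_{jP}\,(B_j,P).$$
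Here $r$ is bounded independently of $q$, and $P$ runs through a fixed finite set of rational points. Since $z_1$ is a cycle, we have $\sum_jm_{jP}=0$ for each $P$.

Next, we move the points. For each $P$, there is a function $g_P$ with divisor $\sum_jm_{jP}B_j$. We apply Lemma 1(a) to $B_1,\dots,B_r$ and $Z=\{P\}$. It provides a curve $D_P\in\mathcal B$ through $P$ which meets each $B_j$ transversally in rational points, all of which, except possibly $P$, are good on $D_P$. We may require these points to be good on $B_j$ as well, since this only means avoiding $O(1)$ further points. In the same way, $Z=\emptyset$ gives a curve $D\in\mathcal B$.

Let $h_P$ have divisor $D_P-D$, and put
$$z_2=z_1-\sum_P\partial\{g_P,h_P\}.$$
By (9),
$$\operatorname{div}z_2=\operatorname{div}z_1-\sum_{j,P}m_{jP}\langle B_j,D_P-D\rangle .$$
The point $P$ contributes $(B_j,P)-(D_P,P)$ to $\langle B_j,D_P\rangle$. The terms $(B_j,P)$ cancel $\operatorname{div}z_1$. The terms $(D_P,P)$ cancel among themselves, because $\sum_jm_{jP}=0$. Hence $\operatorname{div}z_2$ is a combination of flags $(B,R)$ with $B\in\mathcal B$ and $R$ good on $B$. Moreover, $z_2=z-\partial\gamma$ for some $\gamma\in K_2(E)$.

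It remains to show that $\operatorname{div}z_2$ lies in the $\mathbb Q$-span of $\operatorname{div}\partial\{F^\times,E^\times\}$. Let $c:\mathcal D\to\mathbb Q$ be a linear form vanishing on this span. Fix $A_*\in\mathcal A$ and $B_*\in\mathcal B$. For $A\in\mathcal A$, the divisor $A-A_*$ is the divisor of a function in $\mathbb F_q(x,y)\subseteq F$. So (9) gives $c\langle A-A_*,B-B_*\rangle=0$ for all $B\in\mathcal B$. That is,
$$c\langle A,B\rangle=\lambda_1(A)-\lambda_2(B)$$
for suitable functions $\lambda_1$ on $\mathcal A$ and $\lambda_2$ on $\mathcal B$.

The function on flags with values $c(A,P)-\lambda_1(A)/d$ and $c(B,P)-\lambda_2(B)/d$ therefore satisfies (2). By Proposition 1, there is a function $\varphi$ such that
$$c(B,P)=\varphi(P)+\lambda_2(B)/d$$
for all flags $(B,P)$. The first summand contributes nothing to $c(\operatorname{div}z_2)$, because $z_2$ is a cycle. The second contributes nothing, because principal divisors have degree zero. Thus $c(\operatorname{div}z_2)=0$.

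Consequently $\operatorname{div}z_2$ lies in the span. We clear denominators and use that the kernel of $\operatorname{div}$ is torsion. This gives $Nz_2=\partial\beta$ as claimed. $\square$

### 3.2 Splitting Brauer classes

We fix a compatible system of $\ell$-power roots of unity in $k$. For a field $E\supseteq k$, let
$$h_r:K_2(E)\to\operatorname{Br}(E)$$
be the homomorphism sending $\{a,b\}$ to the class of the symbol algebra $(a,b)$ of degree $\ell^r$. Then $\ell^{r-1}h_r=h_1$, and $h_r\{a,b\}$ is split by $E(a^{1/\ell^r})$. We need two published results.

* (Merkurjev–Suslin [MS]) The map $h_1$ is surjective onto $\operatorname{Br}(E)[\ell]$.
* (Colliot-Thélène–Raskind [CR, Theorem 1.8]) If $E$ is the function field of a smooth projective variety $S$ over $k$, then $\ker\partial=H^0(S,\mathcal K_2)$ is an extension of a finite group by an $\ell$-divisible group.

**Proposition 3.** *Let $E$ be a finite separable extension of $k(x,y)$. Then every class in $\operatorname{Br}(E)[\ell]$ is split by the compositum $EF^{\mathrm{rad}}$.*

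**Proof:** Write the class as $h_1(\alpha)$ with $\alpha=\sum_i\{a_i,b_i\}$.

We first remove the ramification, in the manner of Abhyankar's lemma. Choose $\nu$ such that $\ell^\nu$ exceeds the degrees over $F$ of all $a_i$ and $b_i$. Adjoin to $E$ the $\ell^\nu$-th roots of all nonzero coefficients of their minimal polynomials over $F$. This is a finite extension inside $EF^{\mathrm{rad}}$, and we call it $E$ again.

Let $w:E^\times\to\mathbb Z$ be a discrete valuation. Let $a$ be one of the $a_i,b_i$, with minimal polynomial $\sum_jc_jX^j$. Two nonzero terms of $\sum_jc_ja^j=0$ have the same value, so
$$(j'-j)\,w(a)=w(c_j)-w(c_{j'})\in\ell^\nu\mathbb Z$$
for some $j,j'$ with $0<j'-j<\ell^\nu$. Hence $\ell$ divides $w(a)$. It follows that all tame symbols of $\alpha$ are $\ell$-th powers.

By resolution of singularities for surfaces, we can choose a model $S$ as in Section 3.1 on which all components of the divisors of the $a_i$ and $b_i$ are smooth. Then $\partial\alpha=\ell z$, with $z$ supported on these curves. The element $z$ is a cycle, since $\bigoplus_P\mathbb Z$ is torsion-free.

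Let $\gamma$, $\beta$ and $N$ be given by Proposition 2. Replacing $\alpha$ by $\alpha-\ell\gamma$ does not change $h_1(\alpha)$, and afterwards
$$\partial(N\alpha-\ell\beta)=0 .$$
By the result of Colliot-Thélène and Raskind, there is an integer $M\ge1$ such that $M(N\alpha-\ell\beta)$ is killed by every $h_r$. Write $MN=\ell^su$ with $u$ prime to $\ell$. Then
$$u\,h_1(\alpha)=h_{s+1}(MN\alpha)=\ell M\,h_{s+1}(\beta).$$
The right side is a sum of classes of symbol algebras $(f,g)$ of degree $\ell^{s+1}$ with $f\in F^\times$. All of them are split by $EF^{\mathrm{rad}}$. Since $u$ is prime to $\ell$, so is $h_1(\alpha)$. $\square$

**Theorem 1.** *Let $\Phi$ be a field of transcendence degree at most 2 over $\mathbb F_p$ whose field of constants is infinite. Then*
$$\operatorname{cd}_\ell(\Phi^{\mathrm{rad}})\le1 .$$
*Equivalently, the $\ell$-Sylow subgroups of $G_{\Phi^{\mathrm{rad}}}$ are free pro-$\ell$ groups.*

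**Proof:** We use the following facts from [Se, I.3.3, I.4.2, II.3]. Cohomological $\ell$-dimension does not increase in algebraic extensions, and it is unchanged in those of degree prime to $\ell$. It is at most 1 if and only if the $\ell$-Sylow subgroups are free. For a field of characteristic $p$, this holds if and only if no finite separable extension has $\ell$-torsion in its Brauer group.

The extension $k/\mathbb F_p(\mu_{\ell^\infty})$ has degree prime to $\ell$. So it suffices to bound $\operatorname{cd}_\ell(k\Phi^{\mathrm{rad}})$. In transcendence degree at most 1, Tsen's theorem applies.

In transcendence degree 2, let $k_0$ be the field of constants of $\Phi$. Then $\Phi$ is algebraic over a subfield $F=k_0(x,y)$, and it is enough to treat $kF^{\mathrm{rad}}$. Let $K$ be a finite separable extension of $kF^{\mathrm{rad}}$. Every class in $\operatorname{Br}(K)[\ell]$ comes from $\operatorname{Br}(E)[\ell]$ for some subfield $E\subseteq K$ which is finite and separable over $k(x,y)$. As $K$ contains $EF^{\mathrm{rad}}$, the class is zero by Proposition 3. $\square$

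**Corollary 1.** *Let $\Phi$ be a field of transcendence degree at most 2 over $\mathbb F_p$ which contains all $\ell$-power roots of unity. Then the following pro-$\ell$ groups are free:*

1. *the commutator subgroup of an $\ell$-Sylow subgroup of $G_\Phi$;*
2. *the commutator subgroup of the maximal pro-$\ell$ quotient of $G_\Phi$;*
3. *the $\ell$-Sylow subgroups of the commutator subgroup of $G_\Phi$.*

*If $\Phi$ contains $k$, then $G_{\Phi^{\mathrm{ab}}}$ is a projective profinite group. In particular, Bogomolov's conjecture holds for the function field of every surface over $\overline{\mathbb F}_p$.*

**Proof:** The field $\Phi$ has infinitely many constants, and by Kummer theory $\Phi^{\mathrm{rad}}$ is its maximal abelian pro-$\ell$ extension. For (1), apply Theorem 1 to the fixed field of the Sylow subgroup. The group in (2) is the maximal pro-$\ell$ quotient of $G_{\Phi^{\mathrm{rad}}}$, and its $H^2$ with coefficients in $\mathbb Z/\ell$ injects into $H^2(\Phi^{\mathrm{rad}},\mathbb Z/\ell)=0$. Assertion (3) follows from $\Phi^{\mathrm{rad}}\subseteq\Phi^{\mathrm{ab}}$.

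If $k\subseteq\Phi$, then (3) holds for every $\ell\ne p$. Every field of characteristic $p$ has $\operatorname{cd}_p\le1$. Hence $\operatorname{cd}(\Phi^{\mathrm{ab}})\le1$, which means that $G_{\Phi^{\mathrm{ab}}}$ is projective. $\square$

Mahdavi-Hezavehi asked whether a field with divisible multiplicative group has trivial Brauer group. This is known in characteristic zero (see [ABGV, §3]).

**Corollary 2.** *Let $\Phi$ be as in Theorem 1. If $\Phi^\times$ is $\ell$-divisible, then $\operatorname{Br}(\Phi)[\ell]=0$. If $\Phi^\times$ is divisible, then $\operatorname{Br}(\Phi)=0$.*

**Proof:** Under the first hypothesis, $\Phi^{\mathrm{rad}}=\Phi(\mu_{\ell^\infty})$. By Theorem 1, every $\ell$-torsion class is split by a finite extension of the constants. It is then split by the maximal subextension of $\ell$-power degree, which is cyclic. The relative Brauer group of that extension is a quotient of $\Phi^\times$ killed by a power of $\ell$, so it is zero.

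If $\Phi^\times$ is divisible, this applies to every $\ell\neq p$. Moreover $\Phi$ is then perfect, so $\operatorname{Br}(\Phi)$ has no $p$-torsion. $\square$

**Remark 1.** The general conjecture remains open. Our proof needs arbitrarily large finite subfields of $\Phi$, and it uses that two curves on a surface meet in finitely many points. It does not cover finite constant fields, transcendence degree at least 3, or characteristic zero. Nor do we show that the projective group $G_{\Phi^{\mathrm{ab}}}$ is a free profinite group.
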